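\documentclass[12pt]{article}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{hyp}[thm]{Hypothesis}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{counterexample}[thm]{Counterexample}

\newcommand{\de}{\mathrm{d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\ind}{\mathbf{1}}

\title{A Stochastic Gronwall Lemma for Singular Kernels and Non-Existence of Strong Solutions of the Rough Heston Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the stochastic Volterra equation with kernel $t^{\alpha-1}$, $\frac12<\alpha<1$, affine drift and diffusion coefficient $x^\gamma$, $\frac12\le\gamma\le1$, is strongly well-posed if and only if $2\alpha\gamma\ge1$. Below this threshold, pathwise uniqueness fails among non-negative solutions, and there is no solution on any Brownian filtration. In particular, the rough Heston equation has no strong solution for any Hurst index in $(0,\frac12)$. The positive result, which is new at the critical exponent, holds for all locally $\frac1{2\alpha}$-H\"older diffusion coefficients and locally monotone drifts. It follows from a stochastic Gronwall lemma for Volterra processes.
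\end{abstract}

\noindent\textbf{\textit{Keywords: }}stochastic Gronwall lemma, path-dependent stochastic differential equations, stochastic Volterra equations, rough Heston model, pathwise uniqueness, non-Brownian filtration

\section{Introduction}
Let $W$ be a real Wiener process on a stochastic basis $(\Omega,\F,(\F_t)_{t\ge0},\PP)$ with the usual conditions. For $\alpha\in(\frac12,1)$, put $K(t):=t^{\alpha-1}/\Gamma(\alpha)$ if $t>0$ and $K(t):=0$ otherwise. Our subject is the equation with memory
\begin{equation}\label{sve}
X(t)=x_0+\int_0^tK(t-s)f(X(s))\,\de s+\int_0^tK(t-s)g(X(s))\,\de W(s),\qquad t\ge0.
\end{equation}
A \emph{solution} is a continuous adapted process which satisfies \eqref{sve} on some such basis. It is \emph{strong} if it is adapted to the completed filtration of $W$. The main example is
\begin{equation}\label{power}
f(x)=\theta-bx,\qquad g(x)=\nu x^\gamma,\qquad X\ge0,
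\end{equation}
where $b\in\R$, $\nu>0$, $\gamma\in[\frac12,1]$, and $x_0,\theta\ge0$ are not both zero. For $\gamma=\frac12$ this is the variance equation of the \emph{rough Heston model} \cite{ER} with Hurst index $\alpha-\frac12$. It also describes scaling limits of Hawkes processes \cite{JR}.

In the memoryless case $\alpha=1$, the Yamada--Watanabe theorem \cite{YW} gives pathwise uniqueness for all $\gamma\ge\frac12$, and this extends to smooth kernels \cite{AE}. For the singular kernel $K$, strong well-posedness is classical under Lipschitz and slightly weaker conditions (e.g.~\cite{Wang}). Mytnik and Salisbury \cite{MySa} proved pathwise uniqueness when $g$ is H\"older continuous of order $\gamma>\frac1{2\alpha}$, and Pr\"omel and Scheffels \cite{PS} included Lipschitz drifts. This range never contains the square root. For the rough Heston equation, existence and uniqueness in law are known \cite{ALP}. To our knowledge, strong existence and pathwise uniqueness have remained open for every $\alpha<1$.

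Equation \eqref{sve} is a path-dependent SDE for the semimartingale $Z:=\int_0^\cdot f(X)\,\de s+\int_0^\cdot g(X)\,\de W$, because $X-x_0$ is the fractional derivative $\frac{\de}{\de t}(K*Z)$. For path-dependent SDEs with monotone coefficients, von Renesse and Scheutzow \cite{RS} and Mehri and Scheutzow \cite{MS} reduce uniqueness to an inequality
\[
0\le Y(t)\le c\int_0^t\sup_{u\le s}Y(u)\,\de s+M(t)+H(t)
\]
with a local martingale $M$. Their stochastic Gronwall lemmas then bound $Y$ in terms of $c$ and $H$ only. This method does not reach \eqref{sve}: the fractional derivative is unbounded in the supremum norm, and the difference of two solutions is in general not a semimartingale.

We find the exact H\"older exponent up to which such a noise-independent bound survives, and we show that strong solvability breaks down beyond it.
\begin{itemize}
\item Section \ref{sec:gronwall} contains a stochastic Gronwall lemma for Volterra processes $D$ whose noise coefficient is bounded by a multiple of $|D|^{1/(2\alpha)}$. In Section \ref{sec:wp} it yields pathwise uniqueness for locally monotone $f$ and locally $\frac1{2\alpha}$-H\"older $g$.
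\item Our main result is Theorem \ref{thm:main}. It shows that for \eqref{power} with $2\alpha\gamma<1$ there is no strong solution and pathwise uniqueness fails. There is not even a solution on the filtration of a Wiener process of higher or infinite dimension.
\end{itemize}
Thus \eqref{sve}--\eqref{power} is strongly well-posed precisely if $2\alpha\gamma\ge1$, and \emph{the rough Heston equation has no strong solution}.

The reason is that $0$ is a sticky point when $2\alpha\gamma<1$. Near a typical zero of $X$, drift and memory supply a mass of order $t$ during a time $t$. An excursion which survives for that long has a much larger mass, at least $t^\beta$ for some $\beta<1$. A second solution which misses the start of the excursion is therefore unlikely to catch up. Two solutions whose noises have correlation $\rho<1$ do miss each other's excursions, so their distance has a lower bound which is independent of $\rho$. This is impossible for functionals of a Wiener process.

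The last step is Tsirelson's cosiness argument \cite{Ts}, which Warren \cite{Wa} applied to sticky Brownian motion. Sparse clusters created by immigration are the source of the non-uniqueness results for stochastic heat equations in \cite{BMP,MMP,Chen}. We borrow these two ideas, but use none of the results of these papers.

\section{Stochastic Gronwall Lemma for Singular Kernels}\label{sec:gronwall}
In this section, $d$ is a real number, $\zeta$ and $\xi$ are bounded progressively measurable processes, and $\de Z=\zeta\,\de t+\xi\,\de W$ with $Z(0)=0$. For $h>0$ we define
\begin{equation}\label{D}
D(t):=d+\int_0^tK(t-s)\,\de Z(s),\qquad D_h(t):=d+\int_0^tK(t+h-s)\,\de Z(s),
\end{equation}
always taking continuous versions. The process $D_h$ is a semimartingale, and $D_h(t)\to D(t)$ in $L^2(\Omega)$ as $h\to0$.

The first lemma is an It\^o version of a convexity inequality which is standard for deterministic Volterra equations (see e.g.~\cite{Za}). Its proof uses the following fact \cite[Theorem 5.5.4]{GLS}: if $k\not\equiv0$ is locally integrable and completely monotone, then there are a constant $a\ge0$ and a locally integrable, completely monotone function $l$ with $ak+l*k=1$.

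\begin{lem}\label{lem:ito}
Let $\phi\in C^2(\R)$ be convex with bounded first and second derivatives. Then
\[
\E\phi(D_h(t))\le\phi(d)+\int_0^tK(t+h-s)\,\E\Big[\phi'(D_h(s))\zeta(s)+\tfrac12K(h)\phi''(D_h(s))\xi(s)^2\Big]\de s.
\]
\end{lem}

\begin{proof}
Take $a$ and $l$ as above for $k:=K(\cdot+h)$. Letting $t\to0$ in $ak+l*k=1$ gives $a=1/K(h)$. Differentiating gives $ak'+k(0)l+k'*l=0$, so $l\in C^1([0,\infty))$. Since $l'\le0$, every continuous function $y$ satisfies
\begin{equation}\label{marchaud}
(l*y)'(t)=l(t)y(t)+\int_0^t|l'(t-s)|\,(y(t)-y(s))\,\de s.
\end{equation}
Put $Y:=D_h-d$ and $V:=\phi(D_h)-\phi(d)$. By \eqref{marchaud}, convexity of $\phi$ and $l\ge0$,
\[
\phi'(D_h)\,(l*Y)'\ge(l*V)'.
\]
From $1*Y=k*Z$ we get $aY+l*Y=Z$. It\^o's formula therefore yields
\[
a\,\de V+(l*V)'\,\de t\le\phi'(D_h)\,\de Z+\tfrac12K(h)\phi''(D_h)\xi^2\,\de t.
\]
Let $v:=\E V$, and let $e(s)$ be the expectation under the integral in the statement. The function $F:=av+l*v$ is absolutely continuous with $F(0)=0$ and $F'\le e$. As $k*F=1*v$, we conclude that $v=k*F'\le k*e$.
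\end{proof}

The next lemma says that $D$ is small wherever $D_h$ is small, with no loss in the exponent. The idea of exploiting improved regularity near zeros comes from \cite{MPS,MySa}.

\begin{lem}\label{lem:zeros}
Suppose that $|\zeta|\le c$ and $|\xi|\le c|D|^{1/(2\alpha)}$, and let
\[
U_h(t):=h^{-\alpha}|D(t)|\,\ind_{\{|D_h(t)|\le h^\alpha\}}.
\]
Then $\E U_h(t)^2\le C$ for all $t,h>0$, where $C$ depends only on $\alpha$ and $c$.
\end{lem}

\begin{proof}
Write $\gamma:=\frac1{2\alpha}$ and note that $\alpha+\gamma<\frac32$. The process $h^{-\alpha}D(h\,\cdot)$ is again of the form \eqref{D}, with coefficients $\zeta(h\,\cdot)$ and $h^{-1/2}\xi(h\,\cdot)$. These satisfy the assumptions with the same $c$, so we may take $h=1$.

Fix $t$, put $t':=t+1$, and let
\[
\Lambda:=\sup_{s\le t}\frac{|D(s)|}{t'-s}\in[\,|D(t)|,\infty).
\]
For $x\ge1$, set $\xi_x(u):=\xi(u)$ if $u\le t$ and $|\xi(u)|\le c(2x(t'-u))^\gamma$, and $\xi_x(u):=0$ otherwise. Let $I_x(s):=\int_0^sK(s-u)\xi_x(u)\,\de W(u)$.

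Let $p\ge2$, $R\ge1$ and $(t'-R)^+\le s<s+\delta\le t'$. The Burkholder--Davis--Gundy inequality gives
\begin{align*}
\|I_x(s+\delta)-I_x(s)\|_{L^p}^2&\le C_px^{2\gamma}\int_0^\infty(K(v)-K(v-\delta))^2(R+v)^{2\gamma}\,\de v\\
&\le C_px^{2\gamma}R^{2\gamma}\delta^{2\alpha-1},
\end{align*}
where the integral converges at infinity because $2\alpha-4+2\gamma<-1$. For large $p$, Kolmogorov's criterion bounds the $L^p$-norm of the oscillation of $I_x$ on $[(t'-R)^+,t']$ by $C_px^\gamma R^{\alpha+\gamma-1/2}$. The exponent of $R$ is less than $1$. Summing over $R=2,4,8,\dots$, we obtain
\[
\|G_x\|_{L^p}\le C_px^\gamma,\qquad\text{where}\quad G_x:=\sup_{s\le t}\frac{|I_x(s)-I_x(t')|}{t'-s}.
\]
On $\{\Lambda\le2x\}$ we have $\xi_x=\xi\ind_{[0,t]}$. Hence, almost surely on this event,
\[
|D(s)-D_1(t)|\le|I_x(s)-I_x(t')|+C(t'-s)^\alpha\qquad\text{for all }s\le t,
\]
the last term being the contribution of $\zeta$. If also $|D_1(t)|\le1$, then $\Lambda\le1+C+G_x$. Consequently, for $x\ge2(1+C)$,
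\[
\PP\big(x<\Lambda\le2x,\ |D_1(t)|\le1\big)\le\PP(G_x\ge x/2)\le C_px^{-p(1-\gamma)}.
\]
Choose $p$ so large that $p(1-\gamma)>2$, and sum over dyadic $x$.
\end{proof}

\begin{thm}[Stochastic Gronwall lemma]\label{thm:gronwall}
Let $D$ be given by \eqref{D}, and assume that $|\xi|\le c|D|^{1/(2\alpha)}$ for some constant $c$. Then the following bounds, which do not involve $c$, hold for all $t\ge0$.
\begin{enumerate}[label=(\alph*)]
\item $\displaystyle \E D(t)^+\le d^++\int_0^tK(t-s)\,\E\big[\zeta(s)^+\ind_{\{D(s)\ge0\}}\big]\de s$.
\item If $\lambda\ge0$ and $\zeta\le\lambda D$ on $\{D\ge0\}$, then
\[
\E D(t)^+\le d^+E_\alpha(\lambda t^\alpha),\qquad\text{where}\quad E_\alpha(z):=\sum_{j\ge0}\frac{z^j}{\Gamma(1+j\alpha)}.
\]
\end{enumerate}
\end{thm}

\begin{proof}
\textbf{Part (a)} Increasing $c$, we may assume $|\zeta|\le c$. Choose $\phi_h\in C^2(\R)$ with $\phi_h=0$ on $(-\infty,0]$, $\phi_h'=1$ on $[h^\alpha,\infty)$ and $0\le\phi_h''\le2h^{-\alpha}$. Then $|\phi_h(x)-x^+|\le h^\alpha$, and
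\[
K(h)\phi_h''(D_h)\xi^2\le Ch^{-1}|D|^{1/\alpha}\ind_{\{|D_h|\le h^\alpha\}}=CU_h^{1/\alpha}.
\]
Lemma \ref{lem:ito} gives
\[
\E\phi_h(D_h(t))\le d^++\int_0^tK(t-s)\,\E\Big[\zeta(s)^+\ind_{\{D_h(s)>0\}}+CU_h(s)^{1/\alpha}\Big]\de s.
\]
For fixed $s$, we have $U_h(s)\to0$ in probability as $h\to0$. Indeed, $U_h(s)$ vanishes on $\{D(s)=0\}$, and on the complement the indicator in its definition tends to $0$ in probability. Since $1/\alpha<2$, Lemma \ref{lem:zeros} shows that $\E U_h(s)^{1/\alpha}$ tends to $0$ and is bounded uniformly in $s$ and $h$. Moreover,
\[
\limsup_{h\to0}\E\big[\zeta(s)^+\ind_{\{D_h(s)>0\}}\big]\le\E\big[\zeta(s)^+\ind_{\{D(s)\ge0\}}\big].
\]
The claim follows from the reverse Fatou lemma.

\textbf{Part (b)} By (a), the locally bounded function $v:=\E D^+$ satisfies $v\le d^++\lambda K*v$. Iterating this inequality gives the result.
\end{proof}

\begin{counterexample}
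The exponent $\frac1{2\alpha}$ in Theorem \ref{thm:gronwall} cannot be lowered. Let $\frac12\le\gamma<\frac1{2\alpha}$, $x_0=1$, $f=0$ and $g(x)=x^\gamma$. Theorem \ref{thm:main}, whose proof is independent of this section, provides two different solutions $X,Y$ of \eqref{sve} with the same $W$. Let $\tau_R$ be the first time at which $X\vee Y$ reaches $R$, and take $d=0$, $\zeta=0$ and $\xi=(X^\gamma-Y^\gamma)\ind_{[0,\tau_R]}$. Then $|\xi|\le|D|^\gamma$. For large $R$ the centered process $D$ does not vanish identically, so (a) fails.
\end{counterexample}

\section{Well-posedness up to the Critical Exponent}\label{sec:wp}
We recall three facts from \cite[Section 3]{ALP}, valid for continuous $f$ and $g$ of at most linear growth. Equation \eqref{sve} has a solution. Every solution satisfies $\sup_{t\le T}\E X(t)^2<\infty$ for all $T$. If $x_0\ge0$, $f(0)\ge0$ and $g(0)=0$, then there is a non-negative solution. We also use the general Yamada--Watanabe principle \cite{Ku}: existence and pathwise uniqueness imply that the solution is strong.

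\begin{hyp}\label{hyp:wp}
The functions $f,g:\R\to\R$ are continuous, and for every $R>0$ there are $\lambda_R,c_R\ge0$ such that
\begin{enumerate}[label=(C\arabic*)]
\item $(x-y)(f(x)-f(y))\le\lambda_R|x-y|^2$ for $|x|,|y|\le R$;
\item $|g(x)-g(y)|\le c_R|x-y|^{1/(2\alpha)}$ for $|x|,|y|\le R$;
\item $f$ and $g$ grow at most linearly.
\end{enumerate}
\end{hyp}

\begin{thm}\label{thm:wp}
If Hypothesis \ref{hyp:wp} holds, then \eqref{sve} has a strong solution and solutions are pathwise unique. Solutions $X,Y$ with the same $W$ and initial values $x_0\le y_0$ satisfy $X\le Y$. If $\lambda_R=\lambda$ does not depend on $R$, then also
\[
\E|X(t)-Y(t)|\le|x_0-y_0|\,E_\alpha(\lambda t^\alpha).
\]
\end{thm}

\begin{proof}
Let $X,Y$ be solutions with the same $W$ and arbitrary initial values $x_0,y_0$. For $R>|x_0|\vee|y_0|$, let $\tau_R$ be the first time at which $|X|\vee|Y|$ reaches $R$. Define $D$ by \eqref{D} with
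\[
d=x_0-y_0,\qquad\zeta=(f(X)-f(Y))\ind_{[0,\tau_R]},\qquad\xi=(g(X)-g(Y))\ind_{[0,\tau_R]}.
\]
Then $D=X-Y$ on $[0,\tau_R]$, while $\zeta$ and $\xi$ vanish afterwards. By (C1) and (C2), Theorem \ref{thm:gronwall}(b) applies and gives
\[
\E\big[(X(t)-Y(t))^+\ind_{\{t\le\tau_R\}}\big]\le(x_0-y_0)^+E_\alpha(\lambda_Rt^\alpha).
\]
Letting $R\to\infty$, and exchanging the roles of $X$ and $Y$, we obtain comparison, pathwise uniqueness and the estimate. Strong existence follows from the facts recalled above.
\end{proof}

\begin{remark}
For the stochastic heat equation with space-time white noise, the corresponding exponent is $\frac34$ \cite{MP,MMP}. Uniqueness at that endpoint is the subject of the recent preprint \cite{LXY}.
\end{remark}

\section{Non-Existence of Strong Solutions}\label{sec:main}
From now on all solutions are non-negative. We impose the following conditions, which hold for \eqref{power} when $2\alpha\gamma<1$.

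\begin{hyp}\label{hyp:main}
The functions $f,g:[0,\infty)\to\R$ are continuous, and there are $\lambda,\nu>0$ and $\gamma\in[\frac12,\frac1{2\alpha})$ such that, for all $x\ge0$,
\begin{enumerate}[label=(N\arabic*)]
\item $|f(x)-f(0)|\le\lambda x$;
\item $\nu x^\gamma\le|g(x)|\le\lambda(1+x)$, and $g(0)=0$;
\item $x_0\ge0$, $f(0)\ge0$ and $x_0+f(0)>0$.
\end{enumerate}
\end{hyp}

Solutions exist under these conditions. The last requirement in (N3) only excludes the case in which $X\equiv0$ is the sole solution.

\begin{thm}\label{thm:main}
Assume Hypothesis \ref{hyp:main} and let $T>0$.
\begin{enumerate}[label=(\alph*)]
\item Let $X$ be a solution of \eqref{sve} with respect to $(\F_t)$, and let $B$ be any $(\F_t)$-Wiener process with finitely or countably many independent components. Then $X|_{[0,T]}$ is not measurable with respect to the completion of $\sigma(B)$. In particular, \eqref{sve} has no strong solution.
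\item There are two solutions of \eqref{sve}, on the same stochastic basis and with the same $W$, which differ on $[0,T]$ with positive probability.
\end{enumerate}
\end{thm}

The proof needs some notation and two lemmas. We may assume $T\le1$. Since $\alpha\gamma<\frac12$, we can fix $\beta\in(\alpha,1)$ so close to $1$ that
\begin{equation}\label{kappa}
\kappa:=\beta(1-\gamma)+\gamma(1-\alpha)-\tfrac12>0.
\end{equation}
Let $p\in(2,\infty]$ be the conjugate exponent of $2\gamma$. Constants denoted by $c$ or $C$ are positive and depend only on $\alpha,\beta,\gamma,\lambda,\nu$.

Put $L(t):=t^{-\alpha}/\Gamma(1-\alpha)$, so that $L*K=1$. We call a non-negative continuous adapted process $X$ on $[0,T]$ a \emph{martingale solution} if
\begin{equation}\label{M}
M(t):=\int_0^tL(t-s)(X(s)-x_0)\,\de s-\int_0^tf(X(s))\,\de s
\end{equation}
is a square integrable martingale with $\de\langle M\rangle=g(X)^2\,\de t$. By the stochastic Fubini theorem, every solution is a martingale solution, with $M=\int_0^\cdot g(X)\,\de W$.

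For a martingale solution and $0\le r<u\le T$, define
\[
a_r(u):=x_0L(u)+f(0)+\int_0^r|L'(u-s)|\,X(s)\,\de s.
\]
This is the rate at which the drift and the history up to time $r$ feed the solution at time $u$. The function $a_r$ is $\F_r$-measurable, integrable and non-increasing, and by (N3)
\[
a_r\ge a_*:=x_0L(1)+f(0)>0.
\]
Subtracting \eqref{M} at the times $r\le t$ gives the balance equation
\begin{equation}\label{balance}
\begin{split}
Z_r(t)&:=\int_r^ta_r(u)\,\de u+M(t)-M(r)\\
&\phantom{:}=\int_r^tL(t-s)X(s)\,\de s-\int_r^t\big(f(X(s))-f(0)\big)\de s.
\end{split}
\end{equation}
By (N1),
\begin{equation}\label{twosided}
0\le Z_r(t)\le2\int_r^tL(t-s)X(s)\,\de s\qquad\text{if }L(t-r)\ge\lambda.
\end{equation}

We will use the following martingale inequality twice. Let $\Phi(y):=\PP(|W(1)|\le y)$, so that $\Phi(y)\le y$ and $\Phi(y)<1$. Let $N$ be a continuous local martingale on a time interval starting at $r$, with $N(r)=0$. Let $v>0$, and let $y\ge0$ be $\F_r$-measurable. If $N(t)\ge-y$ whenever $\langle N\rangle(t)\le v$, then
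\begin{equation}\label{dds}
\PP\big(\langle N\rangle(t)\ge v\text{ for some }t\,\big|\,\F_r\big)\le\Phi(y/\sqrt v).
\end{equation}
Indeed, on this event the Dambis--Dubins--Schwarz Brownian motion of $N$, which is independent of $\F_r$, stays above $-y$ up to time $v$. The reflection principle then gives \eqref{dds}.

The first lemma shows that $X$ vanishes at a given time $r$ with positive probability, and that it does so at a definite rate. We measure this by
\[
J(r_0,r):=\int_{r_0}^r(r-s)^{-\alpha-\beta}X(s)\,\de s\in[0,\infty].
\]
As $\alpha+\beta>1$, this integral can be finite only if $X(r)=0$. The argument is in the spirit of Krylov's proof of the compact support property for SPDEs \cite{Kr}.

\begin{lem}\label{lem:quiet}
There is a constant $C_0$ such that, for every martingale solution and all $0\le r_0<r\le T$,
\[
\PP\Big(J(r_0,r)>C_0(r-r_0)^{\kappa/\gamma}\,\Big|\,\F_{r_0}\Big)\le\Phi\Big(\int_{r_0}^r(r-u)^{-\beta}a_{r_0}(u)\,\de u+C_0(r-r_0)^{\kappa/\gamma}\Big).
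\]
\end{lem}

\begin{proof}
For $t\in[r_0,r)$, put $\psi(t):=(r-t)^{-\beta}$ and
\[
N(t):=\int_{r_0}^t\psi\,\de M,\quad V(t):=\int_{r_0}^tL(t-s)X(s)\,\de s,\quad j(t):=\int_{r_0}^t(r-s)^{-\alpha-\beta}X(s)\,\de s.
\]
By \eqref{balance}, $V$ is a continuous semimartingale. Integration by parts and Fubini's theorem give
\[
\int_{r_0}^t\psi\,\de V=\int_{r_0}^t\Big[\psi(t)L(t-s)-\int_s^t\psi'(u)L(u-s)\,\de u\Big]X(s)\,\de s.
\]
After another integration by parts, the term in square brackets equals
\[
\psi(s)L(t-s)-\int_s^t(\psi(u)-\psi(s))\,|L'(u-s)|\,\de u\ \ge\ -C(r-s)^{-\alpha-\beta}.
\]
Here we extended the integral up to $r$, and $C=\int_0^1((1-v)^{-\beta}-1)|L'(v)|\,\de v$ is finite because $\alpha,\beta<1$. Using \eqref{balance}, (N1) and $\psi(s)\le(r-s)^{-\alpha-\beta}$, we obtain
\begin{equation}\label{lower}
N(t)\ge-\int_{r_0}^r\psi(u)a_{r_0}(u)\,\de u-Cj(t).
\end{equation}

Next, write the integrand of $j$ as $\psi(s)^{1/\gamma}X(s)\cdot(r-s)^{\beta/\gamma-\alpha-\beta}$. By \eqref{kappa},
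\[
\frac\beta\gamma-\alpha-\beta+\frac1p=\frac\kappa\gamma>0.
\]
Hence H\"older's inequality and (N2) give
\begin{equation}\label{holder}
j(t)\le C(r-r_0)^{\kappa/\gamma}\langle N\rangle(t)^{1/(2\gamma)}.
\end{equation}
Take $C_0$ large, and let $y$ be the argument of $\Phi$ in the statement. By \eqref{lower} and \eqref{holder}, $N\ge-y$ as long as $\langle N\rangle\le1$. Moreover, $J(r_0,r)\le C_0(r-r_0)^{\kappa/\gamma}$ if $\langle N\rangle$ never reaches $1$. Now apply \eqref{dds} with $v=1$.
\end{proof}

Fix $t_0:=T/2$. For a martingale solution, $\eta>0$ and $0<\ell\le T/6$, consider the $\F_{t_0}$-measurable event
\[
A(\eta,\ell):=\big\{a_{t_0}(u)\le\eta(u-t_0)^{\beta-1}\text{ for all }u\in(t_0,t_0+3\ell]\big\}.
\]
Lemma \ref{lem:quiet} with $r_0=0$ shows that $J(0,t_0)<\infty$ with positive probability. For $s<t_0<u$ we have
\[
(u-t_0)^{1-\beta}|L'(u-s)|\le C(t_0-s)^{-\alpha-\beta}.
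\]
By dominated convergence, $(u-t_0)^{1-\beta}a_{t_0}(u)\to0$ as $u\downarrow t_0$ on $\{J(0,t_0)<\infty\}$. Therefore, for every $\eta>0$,
\begin{equation}\label{positive}
\PP(A(\eta,\ell))>0\qquad\text{for all sufficiently small }\ell.
\end{equation}

The second lemma is the core of the proof. The point is that its lower bound does not depend on $\rho$. Superscripts $1$ and $2$ indicate the solution to which an object belongs.

\begin{lem}\label{lem:sep}
There are $\eta>0$ and $\ell_0\in(0,T/6]$ with the following property. Let $X^1,X^2$ be martingale solutions with respect to the same filtration, and suppose that for some $\rho\in(0,1)$
\begin{equation}\label{corr}
\de\langle M^1,M^2\rangle\le\rho\,|g(X^1)g(X^2)|\,\de t.
\end{equation}
Then, for all $\ell\le\ell_0$,
\[
\E\sup_{t\le T}|M^1(t)-M^2(t)|\ge\frac{a_*\ell}{64}\,\PP\big(A^1(\eta,\ell)\cap A^2(\eta,\ell)\big).
\]
\end{lem}

\begin{proof}
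Put $C_1:=\frac2{1-\beta}+\int_0^\infty v^{-\beta}|L'(1+v)|\,\de v\ge1$. Choose $\eta$, and then $\ell_0$, such that
\[
C_1\eta\le\tfrac14,\qquad\eta\int_0^1(1-v)^{-\beta}v^{\beta-1}\,\de v\le\tfrac18,\qquad C_0(2\ell_0)^{\kappa/\gamma}\le\eta\wedge\tfrac18,\qquad L(3\ell_0)\ge\lambda.
\]
One further smallness condition on $\ell_0$, independent of $\rho$, appears in the proof of (iii) below. Write $A^k:=A^k(\eta,\ell)$ and $t_1:=t_0+3\ell$. The bounds \eqref{twosided} are valid throughout $[t_0,t_1]$.

For $n\in\N$, let $\varepsilon:=\ell/(2n)$. For $i=0,\dots,n-1$ and $k=1,2$, define
\begin{gather*}
r_i:=t_0+\ell+2i\varepsilon,\qquad r_i':=r_i+\varepsilon,\qquad m_i^k:=\int_{r_i}^{r_i'}a^k_{r_i}(u)\,\de u\ge a_*\varepsilon,\\
N_i^k(t):=m_i^k+M^k(t)-M^k(r_i),\qquad t\in[r_i,t_1].
\end{gather*}
By \eqref{balance},
\begin{equation}\label{NZ}
N_i^k(t)=Z^k_{r_i}(t)+\int_t^{r_i'}a^k_{r_i}(u)\,\de u,
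\end{equation}
where the integral is negative for $t>r_i'$. Thus $N_i^k>0$ on $[r_i,r_i')$, and $N_i^k\le Z^k_{r_i}$ on $[r_i',t_1]$. With $\inf\emptyset=\infty$, let
\begin{gather*}
S_i:=\inf\big\{t\in[r_i',t_1]:N_i^1(t)\le(t-r_i')^\beta\big\},\\
F_i:=A^1\cap A^2\cap\big\{J^1(t_0,r_i)\vee J^2(t_0,r_i)\le\eta\big\}\cap\{m_i^1\ge m_i^2\}\in\F_{r_i},\\
G_i:=F_i\cap\{S_i>t_1\}.
\end{gather*}
On $G_i$, both solutions vanish at $r_i$, and $X^1$ then starts an excursion which lasts until $t_1$. We will establish the following five statements.
\begin{enumerate}[label=(\roman*)]
\item After exchanging $X^1$ and $X^2$ if necessary, $\sum_i\PP(F_i)\ge\frac n4\PP(A^1\cap A^2)$.
\item The events $G_0,\dots,G_{n-1}$ are pairwise disjoint.
\item $\E\big[N_i^1(t_1)\ind_{\{S_i>t_1\}}\,\big|\,\F_{r_i}\big]\ge\frac34m_i^1$.
\item On $F_i$, we have $m_i^1\le\varepsilon^\beta$ and $\int_{r_i'}^{t_1}(u-r_i')^{-\beta}a^2_{r_i}(u)\,\de u\le\frac14$.
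\item If $n$ is large enough, depending only on $\rho$ and $\beta$, then on $F_i$
\[
\E\big[(N_i^1\wedge N_i^2)(t_1)\ind_{\{S_i>t_1\}}\,\big|\,\F_{r_i}\big]\le\tfrac12m_i^1.
\]
\end{enumerate}

These statements imply the lemma. Let $\Delta:=\sup_{t\le T}|M^1(t)-M^2(t)|$. By (iii) and (v),
\[
\E\big[(N_i^1-N_i^2)^+(t_1)\ind_{G_i}\big]\ge\tfrac14\E\big[m_i^1\ind_{F_i}\big]\ge\tfrac14a_*\varepsilon\,\PP(F_i).
\]
By (iv), $(N_i^1-N_i^2)^+(t_1)\le\varepsilon^\beta+2\Delta$ on $G_i$. Summing over $i$ and using (i) and (ii), we get
\[
\varepsilon^\beta+2\E\Delta\ge\frac{a_*\varepsilon n}{16}\PP(A^1\cap A^2)=\frac{a_*\ell}{32}\PP(A^1\cap A^2).
\]
The assertion follows as $n\to\infty$.

\paragraph*{Proof of (i):} Apply Lemma \ref{lem:quiet} on $[t_0,r_i]$, an interval of length at most $2\ell$. By the choice of $\eta$ and $\ell_0$,
\[
\PP\big(J^k(t_0,r_i)>\eta\,\big|\,\F_{t_0}\big)\le\tfrac18+\tfrac18\qquad\text{on }A^k.
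\]
So the event obtained from $F_i$ by dropping the condition $m_i^1\ge m_i^2$ has probability at least $\frac12\PP(A^1\cap A^2)$. This event is symmetric in $X^1$ and $X^2$, as are the hypothesis and the conclusion of the lemma. One of the two labellings retains at least half of the sum over $i$.

\paragraph*{Proof of (ii):} Let $i<j$, so that $r_j-r_i'\ge\frac12(r_j-r_i)$. On $G_i$, by \eqref{NZ}, \eqref{twosided} and $L(v)\le v^{-\alpha}$,
\[
\tfrac12(r_j-r_i)^\beta<N_i^1(r_j)\le2\int_{r_i}^{r_j}(r_j-s)^{-\alpha}X^1(s)\,\de s\le2(r_j-r_i)^\beta J^1(t_0,r_j).
\]
Thus $J^1(t_0,r_j)>\frac14\ge\eta$, and $F_j$ does not occur.

\medskip
In the remaining steps $i$ is fixed and omitted from the notation, and we put $\bar S:=S\wedge t_1$. Note that $N^1\ge0$ on $[r,\bar S]$, and that $N^1(S)=(S-r')^\beta$ if $S\le t_1$.

\paragraph*{Proof of (iii):} Let $0<t\le t_1-r'$. On $\{S\ge r'+t\}$, \eqref{NZ} and \eqref{twosided} yield
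\[
\frac{t^{1+\beta}}{1+\beta}\le\int_{r'}^{r'+t}N^1(u)\,\de u\le2\int_r^{r'+t}w(s)X^1(s)\,\de s,\qquad w(s):=\int_{r'\vee s}^{r'+t}L(u-s)\,\de u.
\]
We have $w(s)\le Ct^{1-\alpha}$ for all $s$, and $w(s)\le tL(r'-s)$ for $s<r'$. Since $\alpha p>1$, it follows that $\|w\|_{L^p}\le Ct^{1-\alpha+1/p}$. H\"older's inequality and (N2) now show that, on $\{S\ge r'+t\}$,
\[
\langle N^1\rangle(r'+t)\ge c\,t^{2\gamma(\alpha+\beta-1)+1}=c\,t^{2\beta-2\kappa}.
\]
Applying \eqref{dds} to $N^1(\cdot\wedge\bar S)-m^1$ with $y=m^1$, we obtain
\[
\PP(S\ge r'+t\,|\,\F_r)\le Cm^1t^{\kappa-\beta}.
\]
Therefore
\[
\E\big[N^1(S)\ind_{\{S\le t_1\}}\,\big|\,\F_r\big]\le\int_0^{t_1-r'}\beta t^{\beta-1}\,\PP(S\ge r'+t\,|\,\F_r)\,\de t\le Cm^1\ell^\kappa.
\]
We require $\ell_0$ to be so small that $C\ell_0^\kappa\le\frac14$. Since $\E[N^1(\bar S)\,|\,\F_r]=m^1$, statement (iii) follows.

\paragraph*{Proof of (iv):} For $u\in(r,t_1]$,
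\[
a_r^k(u)=a^k_{t_0}(u)+\int_{t_0}^r|L'(u-s)|X^k(s)\,\de s.
\]
On $A^k$ the first term is at most $\eta\ell^{\beta-1}$, because $u-t_0\ge\ell$. As $t_1-r\le2\ell$, Fubini's theorem shows that on $F_i$
\[
\int_r^{t_1}(u-r)^{-\beta}a_r^k(u)\,\de u\le\frac{2\eta}{1-\beta}+J^k(t_0,r)\int_0^\infty v^{-\beta}|L'(1+v)|\,\de v\le C_1\eta\le\frac14.
\]
This implies $m^1\le\varepsilon^\beta$. It also implies the second bound, since $a_r^2$ is non-increasing.

\paragraph*{Proof of (v):} We work on $F_i$. Let $\tau$ be the first zero of $N^2$ in $[r,t_1]$, with $\tau=\infty$ if there is none. On $\{S>t_1\}$ we distinguish the cases $\tau\le t_1$ and $\tau>t_1$.

For the first case, optional stopping gives $\E[N^2(\bar S)\ind_{\{\tau\le\bar S\}}\,|\,\F_r]=0$. So the positive and negative parts of this variable have the same conditional mean. By \eqref{NZ} and $Z_r^2\ge0$,
\[
N^2(\bar S)^-\le\int_{r'}^{\bar S}a_r^2(u)\,\de u.
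\]
Markov's inequality for $N^1(u\wedge S)$ gives $\PP(S>u\,|\,\F_r)\le m^1(u-r')^{-\beta}$ for $u\in(r',t_1]$. Together with (iv), this yields
\begin{equation}\label{case1}
\E\big[N^2(t_1)^+\ind_{\{\tau\le t_1<S\}}\,\big|\,\F_r\big]\le\int_{r'}^{t_1}a_r^2(u)\,\PP(S>u\,|\,\F_r)\,\de u\le\tfrac14m^1.
\end{equation}

For the second case, put $q:=1/(1+\rho)\in(\frac12,1)$. Before $S\wedge\tau$, both $N^1$ and $N^2$ are strictly positive. Let $\sigma_k:=|g(X^k)|/N^k$. By It\^o's formula and \eqref{corr}, the drift of $(N^1N^2)^q$ is at most
\[
\frac q2(N^1N^2)^q\Big[(q-1)(\sigma_1^2+\sigma_2^2)+2q\rho\,\sigma_1\sigma_2\Big]=-\frac{q(1-q)}2(N^1N^2)^q(\sigma_1-\sigma_2)^2\le0.
\]
Localization and Fatou's lemma give
\[
\E\big[(N^1N^2)^q(t_1)\ind_{\{S\wedge\tau>t_1\}}\,\big|\,\F_r\big]\le(m^1m^2)^q\le(m^1)^{2q}.
\]
On $\{S>t_1\}$ we have $N^1(t_1)\ge(t_1-r')^\beta\ge\ell^\beta$. Using $x\wedge y\le x^{1-2q}(xy)^q$ for $x,y>0$, and the bound $m^1\le\varepsilon^\beta$, we conclude that
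\begin{equation}\label{case2}
\E\big[(N^1\wedge N^2)(t_1)\ind_{\{S\wedge\tau>t_1\}}\,\big|\,\F_r\big]\le\Big(\frac{m^1}{\ell^\beta}\Big)^{2q-1}m^1\le(2n)^{-\beta(2q-1)}m^1.
\end{equation}
For large $n$ the right-hand side is at most $\frac14m^1$. Adding \eqref{case1} and \eqref{case2} proves (v).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
\textbf{Part (a)} Suppose that $X|_{[0,T]}$ is measurable with respect to the completion of $\sigma(B)$. The increments of $B$ after time $t$ are independent of $\F_t$, so $X$ is adapted on $[0,T]$ to the completed filtration of $B$. By \eqref{M}, the same is true for $M$. The martingale representation theorem gives predictable functionals $\xi_j$ with
\[
M=\sum_j\int_0^\cdot\xi_j(s,B)\,\de B_j(s),\qquad\sum_j\xi_j(s,B)^2=g(X(s))^2\quad\de s\otimes\PP\text{-a.e.}
\]
Write $X|_{[0,T]}=\Xi(B)$ with a Borel map $\Xi$. Take $\eta$ and $\ell_0$ from Lemma \ref{lem:sep}. By \eqref{positive}, we can fix $\ell\le\ell_0$ with $\PP(A(\eta,\ell))>0$.

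Let $B'$ be an independent copy of $B$, and let $B^\rho:=\rho B+\sqrt{1-\rho^2}\,B'$ for $\rho\in(0,1)$. Both $B$ and $B^\rho$ are Wiener processes in the completed filtration of $(B,B')$. Hence $X^1:=\Xi(B)$ and $X^2:=\Xi(B^\rho)$ are martingale solutions in that filtration. Moreover,
\[
\de\langle M^1,M^2\rangle=\rho\sum_j\xi_j(t,B)\xi_j(t,B^\rho)\,\de t\le\rho\,|g(X^1)g(X^2)|\,\de t,
\]
so Lemma \ref{lem:sep} applies for every $\rho\in(0,1)$.

As $\rho\uparrow1$, the processes $B^\rho$ converge to $B$, and they all have the same law. By Lusin's theorem, $\Theta(B^\rho)\to\Theta(B)$ in probability for every Borel map $\Theta$ with values in a separable metric space. We apply this to the path of $M$ and to the indicator of $A(\eta,\ell)$. Since $\sup_{t\le T}|M(t)|$ is square integrable, we obtain
\[
\E\sup_{t\le T}|M^1(t)-M^2(t)|\to0,\qquad\PP\big(A^1(\eta,\ell)\cap A^2(\eta,\ell)\big)\to\PP(A(\eta,\ell))>0.
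\]
This contradicts Lemma \ref{lem:sep}.

\textbf{Part (b)} Start from any solution, and take two copies $X,Y$ of it which are conditionally independent given $W$. By the Yamada--Watanabe construction \cite{YW,Ku}, both solve \eqref{sve} with respect to the usual augmentation of the filtration of $(X,Y,W)$. If they agreed on $[0,T]$ almost surely, then the conditional law of $X|_{[0,T]}$ given $W$ would be a point mass. This is excluded by (a).
\end{proof}

\begin{cor}\label{cor}
For equation \eqref{sve} with the coefficients \eqref{power}, the following are equivalent.
\begin{enumerate}[label=(\alph*)]
\item $2\alpha\gamma\ge1$.
\item Non-negative solutions are pathwise unique.
\item There is a non-negative strong solution.
\item There is a non-negative solution on the completed filtration of a Wiener process of some finite or countable dimension.
\end{enumerate}
For the rough Heston equation, all four statements are false for every $\alpha\in(\frac12,1)$.
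\end{cor}

\begin{proof}
If $2\alpha\gamma\ge1$, apply Theorem \ref{thm:wp} with $g(x)=\nu(x^+)^\gamma$. Since a non-negative solution exists, (b), (c) and (d) follow. If $2\alpha\gamma<1$, then Hypothesis \ref{hyp:main} holds, and Theorem \ref{thm:main} rules out all three.
\end{proof}

\begin{remark}
Measurability with respect to the completion of $\sigma(W)$ is preserved under limits in probability. Under Hypothesis \ref{hyp:main}, therefore, no sequence of approximations computed from $W$ alone can converge to a solution in probability in $L^1([0,T])$. For the rough Heston equation this applies to Euler schemes and to the Markovian approximations of \cite{AE}. Their convergence in law is not affected.
\end{remark}

\begin{remark}
The proof of Theorem \ref{thm:main}(a) uses only these properties of $L$: it is positive, decreasing and convex, $L(0+)=\infty$, and $L(t)+t|L'(t)|\le Ct^{-\alpha}$ on $(0,1]$. Let $K$ be any locally square integrable, completely monotone kernel with $K(t)\ge ct^{\alpha-1}$ near $0$. The theorem from \cite{GLS} quoted in Section \ref{sec:gronwall} gives a completely monotone $L$ with $L*K=1$, and $L(0+)=\infty$ because $K$ is locally integrable. The upper bound follows from $L(t)\int_0^tK\le1$ and $t|L'(t)|\le2L(t/2)$. So (a) holds for all such kernels, for example for $e^{-t}t^{\alpha-1}$.
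\end{remark}

\end{document}
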